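# The tropical vertex at every slope: an algebraic formula and the growth of its coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gross and Pandharipande studied which rays of the standard rank two scattering diagram carry a nontrivial function. We compute the function on every ray from an explicit finite system of polynomial equations. In particular it is algebraic, which answers a question of Kontsevich recorded in their paper. When both initial multiplicities are at least 2, we also determine the exponential size of every coefficient in the dense region, with a power-saving error term. The growth rate is locally Lipschitz, and its exponential is an algebraic number at every lattice point.

## 1. Introduction

Fix positive integers $\ell_1,\ell_2$. For a primitive vector $(a,b)\in\mathbb N^2$ and $f\in 1+w\mathbb Q[[w]]$, let $\theta_{(a,b),f}$ be the automorphism
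$$x\mapsto x\,f(x^ay^b)^{-b},\qquad y\mapsto y\,f(x^ay^b)^{a}$$
of $\mathbb Q[[x,y]]$. The parameter $t$ of [GP] is absorbed into $x$ and $y$. Put $S=\theta_{(1,0),(1+w)^{\ell_1}}$ and $T=\theta_{(0,1),(1+w)^{\ell_2}}$. There is a unique factorization
$$ST=T\Big(\prod_{a,b>0}\theta_{(a,b),f_{a,b}}\Big)S \tag{1}$$
over primitive vectors, with slopes $b/a$ decreasing from left to right. Write $N(ka,kb)=[w^k]f_{a,b}$, and put
$$\mathcal C=\Big\{(a,b)\in\mathbb R_{>0}^2: ab-\frac{a^2}{\ell_1}-\frac{b^2}{\ell_2}>0\Big\},\qquad \|(a,b)\|=\sqrt{ab-\frac{a^2}{\ell_1}-\frac{b^2}{\ell_2}} .$$

### Previous results

**Support.** The main theorem of Gross and Pandharipande [GP, Theorem 5] shows that $f_{a,b}=1$ unless $(a,b)$ lies in the closed cone $ab\ge a^2/\ell_1+b^2/\ell_2$ or in one of two discrete series. They prove the converse for $\ell_1=\ell_2$. Their Theorem 7 says that $f_{a,b}$ is invariant under
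$$\mathsf T_1(a,b)=(\ell_1b-a,b),\qquad \mathsf T_2(a,b)=(a,\ell_2a-b).$$
Gräfnitz and Luo proved the converse in general. By [GHKK, Proposition C.13] and [GL, Theorem 1],
$$f_{a,b}=\prod_{j\ge1}(1+w^j)^{c_j}\ \text{ with } c_j\in\mathbb Z_{\ge0},\qquad\text{and all } c_j\ge1 \text{ if }(a,b)\in\mathcal C. \tag{2}$$

**Formulas.** The formula for $f_{1,1}$ conjectured in [GP] was proved by Reineke [Re] and Reineke–Weist [RW]. Burcroff, Lee and Mou [BLM] express each coefficient of $f_{a,b}$ as a count of gradings of a Dyck path.

Kontsevich asked whether every $f_{a,b}$ is algebraic [GP, §1.4]. Mainiero [Ma] reports that Kontsevich and Soibelman have an indirect argument which produces no equations. The paper [KS] defers the subject to separate work, and I know of no published proof. An equation for $f_{3,2}$ with $\ell_1=\ell_2=3$ is conjectured in [Ma].

**Growth.** For $\ell_1=\ell_2=m\ge3$ and coprime $a,b$, Theorem 1 of [GP] gives $N(a,b)=m\,\chi_m(a,b)$. Here $\chi_m$ is the Euler characteristic of the moduli space of stable $m$-Kronecker modules. Okada [Ok] recently proved Douglas' conjecture [GP, §6]: $\frac1a\log\chi_m(a,b)\to F_m(r)$ as $a\to\infty$ and $b/a\to r$. The function $F_m$ is continuous, and positive inside the cone. Córdova and Shao [CS] conjectured that $e^{F_m(r)}$ is algebraic for rational $r$.

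### New results

**Theorem A.** *Let $\ell_1,\ell_2\ge1$ and let $a,b\ge1$ be coprime. Let $\alpha_1,\dots,\alpha_a,\beta_1,\dots,\beta_b\in\mathbb C[[q]]$ be the unique solution of*
$$\alpha_i^{\,a}=-\prod_{j=1}^b(1-q\alpha_i\beta_j)^{\ell_1},\qquad \beta_j^{\,b}=-\prod_{i=1}^a(1-q\alpha_i\beta_j)^{\ell_2} \tag{3}$$
*whose constant terms list the $a$-th and the $b$-th roots of $-1$. Put $R=\prod_{i,j}(1-q\alpha_i\beta_j)$. Then*
$$f_{a,b}\big(q^{ab}R^{\ell_1\ell_2}\big)=R^{-\ell_1\ell_2/(ab)} .$$
*In particular, $f_{a,b}$ is algebraic over $\mathbb Q(w)$.*

For $a=b=1$, put $E=1/R$. The theorem then recovers the known formula
$$f_{1,1}=E^{\ell_1\ell_2},\qquad E=1+wE^{(\ell_1-1)(\ell_2-1)}. \tag{4}$$

**Theorem B.** *Let $\ell_1,\ell_2\ge2$ and $\ell_1\ell_2>4$. There are constants $C,\kappa>0$ and a function $g:\mathcal C\to(0,\infty)$, homogeneous of degree one and invariant under $\mathsf T_1,\mathsf T_2$, with the following properties.*

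1. *For every lattice point $d\in\mathcal C$, primitive or not,*
$$g(d)-C\|d\|^{1-\kappa}\le\log N(d)\le g(d)+C .$$
2. *The function $g$ is locally Lipschitz. For $2/\ell_1\le b/a\le\ell_2/2$,*
$$\min_{\xi,\eta>0}\frac{\max\{(1+\xi)^{\ell_1b},(1+\eta)^{\ell_2a}\}}{\xi^a\eta^b}\le e^{g(a,b)}\le\min_{\xi,\eta>0}\frac{(1+\xi)^{\ell_1b}(1+\eta)^{\ell_2a}}{\xi^a\eta^b}.$$
3. *For primitive $(a,b)\in\mathcal C$, the radius of convergence of $f_{a,b}$ is $e^{-g(a,b)}$, and this is an algebraic number. The function $f_{a,b}$ is not rational.*

For $\ell_1=\ell_2=m$ we have $F_m(r)=g(1,r)$, so Okada's theorem is sharpened as follows.

**Corollary C.** *Inside the cone, $F_m$ is locally Lipschitz and $e^{F_m(r)}$ is algebraic for every rational $r$. Uniformly over coprime $(a,b)\in\mathcal C$,*
$$\tfrac1a\log\chi_m(a,b)=F_m(b/a)+O(a^{-\kappa}).$$

Beyond [Ok], Theorem B covers unequal multiplicities and non-primitive vectors. It also gives the error term, Lipschitz regularity and the Córdova–Shao conjecture. The proof does not use [Ok]. I do not prove Theorem B when some $\ell_i=1$, and I do not expect the error term to be optimal.

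**Notation.** We write $z^m=x^{m_1}y^{m_2}$. The relation $F\ll F'$ means that $F'-F$ has nonnegative coefficients. Positive constants $c,C$ depend only on $\ell_1,\ell_2$ and may change from line to line.

## 2. Cutting the diagram along a ray

Fix a real $r>0$ and put $\sigma(m)=\sigma_r(m)=rm_1-m_2$. Split the right side of (1) as $UL$. Here $U$ consists of $T$ and the factors of slope $\ge r$, and $L$ consists of the remaining factors and $S$. Define
$$\Phi_r=U^{-1}S=LT^{-1},\qquad X=X_r=\Phi_r(x),\qquad Y=Y_r=\Phi_r(y).$$
The two expressions for $\Phi_r$ give
$$X=U^{-1}(x)=L(x)(1+Y)^{\ell_2},\qquad Y=L(y)=U^{-1}(y)(1+X)^{\ell_1}. \tag{5}$$

Let $\mathcal R_+$ and $\mathcal R_-$ be the sets of power series all of whose monomials have $\sigma>0$ and $\sigma<0$ respectively. Each factor of $L$ multiplies monomials by elements of $1+\mathcal R_+$. Each factor of slope $>r$ multiplies them by elements of $1+\mathcal R_-$. A factor of slope $r$ preserves $\sigma$. Hence
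$$\frac{L(x)}x,\ \frac{L(y)}y\in1+\mathcal R_+,\qquad \frac{U^{-1}(x)}x\in f^{b}(1+\mathcal R_-),\qquad \frac{U^{-1}(y)}y\in f^{-a}(1+\mathcal R_-). \tag{6}$$
Here $f=f_{a,b}(x^ay^b)$ if $r=b/a$ in lowest terms. The powers of $f$ are absent if $r$ is irrational.

By (5) and (6), $X$ and $Y$ are supported in strips:
$$r-\ell_2\le\sigma\le r\ \text{ for }X,\qquad -1\le\sigma\le\ell_1r-1\ \text{ for }Y. \tag{7}$$
The functions occurring in $L$ are $1$ modulo $x$, and those in $U$ are $1$ modulo $y$. So (5) also gives
$$X/x\equiv(1+y)^{\ell_2},\quad Y\equiv y\pmod x;\qquad Y/y\equiv(1+x)^{\ell_1},\quad X\equiv x\pmod y. \tag{8}$$

The next lemma is a rank two form of the positivity of theta functions in [GHKK].

**Lemma 1.** *The series $X,Y$ have nonnegative coefficients, and*
$$X\ll x(1+Y)^{\ell_2},\qquad Y\ll y(1+X)^{\ell_1}. \tag{9}$$
*For $i,j\ge0$, we have $[z^m]X_r^iY_r^j\le[z^m]X_{r'}^iY_{r'}^j$ in each of two cases: $r'<r$ and $\sigma_{r'}(m)\ge0$; or $r'>r$ and $\sigma_{r'}(m)\le0$.*

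*Proof.* Let $F$ be $x^iy^j$, $(1+x)^{\ell_1}/y$ or $(1+y)^{\ell_2}/x$. Work up to a fixed total degree, so that (1) is a finite product. Then $\Phi_r=T^{-1}S$ for large $r$, and $\Phi_r=ST^{-1}$ for small $r$.

Both $T^{-1}S(F)$ and $ST^{-1}(F)$ have nonnegative coefficients. Up to symmetry, the only case that is not immediate is
$$ST^{-1}\Big(\frac{(1+x)^{\ell_1}}y\Big)=\frac1y\Big(1+x\sum_{n\ge1}\binom{\ell_2}{n}y^n(1+x)^{\ell_1n-1}\Big)^{\ell_1}.$$

Every exponent $m$ that occurs has $m_1\ge0$ or $m_2\ge0$. So the sign of $\sigma_s(m)$ is nondecreasing in $s$.

When $r$ decreases through a slope $s=b/a$, the series $\Phi_r(F)$ is transformed by $z^m\mapsto z^mf_{a,b}^{\,a\sigma_s(m)}$. This preserves $\sigma_s$. If the coefficients in the region $\sigma_s\ge0$ are nonnegative, then by (2) they can only increase. These regions shrink as $s$ decreases.

By induction from large $r$, the coefficient $[z^m]\Phi_r(F)$ is therefore nonnegative, and it weakly increases as $r$ decreases, for as long as $\sigma_r(m)\ge0$. The same induction from small $r$, with the inverse transformations, treats $\sigma_r(m)\le0$. This proves positivity and monotonicity.

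In particular, $(1+X)^{\ell_1}/Y\gg1/y$. Multiplying by $yY$ gives the second inequality in (9). The first is symmetric. ∎

## 3. Proof of Theorem A

We read (5) as a pair of Wiener–Hopf factorizations and compute the factors from their roots.

Take $r=b/a$. Let $x_0\in p^b(1+p\,\mathbb C[[p]])$ be the solution of $x_0f_{a,b}(x_0^ap^{ab})^b=p^b$. Substitute
$$x=x_0\zeta^b,\qquad y=p^a\zeta^{-a}.$$
This maps $\mathbb Q[[x,y]]$ into $\mathbb C[\zeta^{\pm1}][[p]]$, and $z^m$ acquires $\zeta$-degree $a\sigma(m)$. Put $w=x_0^ap^{ab}$ and $f=f_{a,b}(w)$. Consider the multiplicative groups
$$\mathcal G_\pm=1+p\,\zeta^{\pm1}\mathbb C[\zeta^{\pm 1}]_{\pm}[[p]],\qquad \mathcal G_0=1+p\,\mathbb C[[p]],$$
where $\mathbb C[\zeta^{\pm1}]_+=\mathbb C[\zeta]$ and $\mathbb C[\zeta^{\pm1}]_-=\mathbb C[\zeta^{-1}]$. Taking logarithms shows that factorizations in $\mathcal G_-\mathcal G_0\mathcal G_+$ are unique.

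By (5) and (6), we have $X=p^b\zeta^bP(\zeta^{-1})$ and $Y=p^a\zeta^{-a}Q(\zeta)$ with $P\in\mathcal G_-$ and $Q\in\mathcal G_+$. Moreover,
$$(1+Y)^{\ell_2}\in f^bP\,\mathcal G_+,\qquad(1+X)^{\ell_1}\in f^aQ\,\mathcal G_-. \tag{10}$$

By Hensel's lemma, the equation $\alpha^a=-Q(p\alpha)$ has solutions $\alpha_1,\dots,\alpha_a\in\mathbb C[[p]]$ whose constant terms are the $a$-th roots of $-1$. Successive division in $\mathbb C[\zeta][[p]]$ gives
$$\zeta^a+p^aQ(\zeta)=H(\zeta)\prod_i(\zeta-p\alpha_i),\qquad H\equiv1\pmod p.$$
Thus $1+Y=H(\zeta)\prod_i(1-p\alpha_i/\zeta)$ with $H\in\mathcal G_0\mathcal G_+$. Setting $\zeta=0$ in the displayed equation gives $H(0)=\prod_i(-\alpha_i)^{-1}$. Comparison with (10) yields
$$P=\prod_i(1-p\alpha_i/\zeta)^{\ell_2},\qquad f^b=\prod_i(-\alpha_i)^{-\ell_2}.$$

In the same way, the solutions $\beta_j$ of $\beta^b=-P(p\beta)$ satisfy $Q=\prod_j(1-p\beta_j\zeta)^{\ell_1}$. The equations defining $\alpha_i$ and $\beta_j$ are now exactly (3), with $q=p^2$. The Jacobian of (3) in the unknowns is invertible at $q=0$. So the solution with the given constant terms is unique and lies in $\mathbb C[[q]]$.

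Multiplying the first $a$ equations of (3) gives $\prod_i(-\alpha_i)^a=R^{\ell_1}$. Therefore
$$f^{ab}=R^{-\ell_1\ell_2},\qquad w=p^{2ab}f^{-ab}=q^{ab}R^{\ell_1\ell_2},$$
which is the stated formula.

By the Jacobian criterion, the $\alpha_i$ and $\beta_j$ are algebraic over $\mathbb Q(q)$. Hence $w(q)$ and $f_{a,b}(w(q))$ are algebraically dependent over $\mathbb Q$. Since $w(q)$ is nonconstant, $f_{a,b}$ is algebraic over $\mathbb Q(w)$. ∎

The formula also shows that $f_{a,b}$ is unchanged when $(a,\ell_1)$ and $(b,\ell_2)$ are exchanged.

## 4. Estimates uniform in the slope

From now on, $\ell_1,\ell_2\ge2$ and $\lambda:=\ell_1\ell_2>4$. In this section $1\le r\le\ell_2/2$.

Use the real coordinates $x=e^{\tau+rs}$ and $y=e^{-s}$, so that $z^m=e^{m_1\tau+\sigma(m)s}$. By (7), $|\sigma|\le\lambda$ on the supports of $X$ and $Y$. Convergence therefore depends only on $\tau$. By (9), $X$ and $Y$ converge together. Let $-G=-G(r)$ be the supremum of the $\tau$ at which they converge.

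Given $\xi,\eta>0$, evaluate at $x=\xi(1+\eta)^{-\ell_2}$ and $y=\eta(1+\xi)^{-\ell_1}$. By (9) and induction on the degree, all truncations satisfy $X\le\xi$ and $Y\le\eta$ there. Thus
$$G\le r\ell_1\log(1+\xi)+\ell_2\log(1+\eta)-\log\xi-r\log\eta. \tag{11}$$

On the half-plane $\tau<-G$, put $\varphi=\log X$ and $\psi=\log Y$. By positivity, (7) and (8), both are strictly convex in $s$ and tend to $+\infty$ as $s\to\pm\infty$. They also satisfy
$$\varphi_\tau\ge1,\qquad \psi_\tau\ge0,\qquad \psi_s\ge-1,\qquad \psi\ge -s.$$
The automorphism $\Phi_r$ preserves $dx\wedge dy/(xy)$ [GP, Lemma 1.1]. Hence
$$\varphi_s\psi_\tau-\varphi_\tau\psi_s=1. \tag{12}$$

**Lemma 2.** *Where $\psi_s<0$, we have $\tau\le\varphi+r\psi-\ell_2\log(1+Y)$. Where $\varphi_s>0$, we have $\tau\le\varphi+r\psi-r\ell_1\log(1+X)$.*

*Proof.* Suppose $\psi_s<0$ at $(\tau_0,s_0)$, and let $\psi_0$ be the value of $\psi$ there. For $\tau\le\tau_0$, the convex function $\psi(\tau,\cdot)$ is smaller than $\psi_0$ just to the right of $s_0$. So there is a unique $s(\tau)\le s_0$ with $\psi=\psi_0$ and $\psi_s<0$. It depends smoothly on $\tau$. It is bounded, because $s(\tau)\ge-\psi_0$.

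Let $W=\varphi+r\psi-\ell_2\log(1+Y)$. Along this curve, (12) gives
$$\frac{dW}{d\tau}=\varphi_\tau-\varphi_s\frac{\psi_\tau}{\psi_s}=-\frac1{\psi_s}\ge1 .$$
As $\tau\to-\infty$ we have $x\to0$ with $s$ bounded, so $W-\tau\to0$ by (8). Hence $W\ge\tau$ at $(\tau_0,s_0)$.

For the second statement, exchange $x$ with $y$, $X$ with $Y$, $\ell_1$ with $\ell_2$, and $r$ with $1/r$. The properties used above are preserved. The coordinate $\tau$ becomes $\tau/r$, and $\partial_s$ becomes $-\partial_s/r$. ∎

**Proposition 3.** *We have $c\le G\le C$. Moreover,*
$$X(e^{-G},1)\le C,\qquad Y(e^{-G},1)\le C, \tag{13}$$
$$(x\partial_xX)(e^{-G-t},1)\ge c\,t^{-1/2}\qquad(0<t\le1). \tag{14}$$

*Proof.* For $\tau<-G$, let $s$ minimize $\varphi+\psi$, and put $\delta=\varphi_s=-\psi_s$ at that point. By (12),
$$\delta\,(\varphi_\tau+\psi_\tau)=1,$$
so $0<\delta\le1$. Both parts of Lemma 2 apply there. They give $-\tau\ge\Lambda(X,Y)$, where
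$$\Lambda(\xi,\eta)=\max\{r\ell_1\log(1+\xi),\ \ell_2\log(1+\eta)\}-\log\xi-r\log\eta .$$
In particular,
$$G\ge\min\Lambda. \tag{15}$$

Put $2\epsilon=1-\frac1{r\ell_1}-\frac r{\ell_2}$. Both fractions are at most $\frac12$, and they are not both $\frac12$, so $\epsilon\ge c$ on our interval. Bound the maximum below by the average with weights $\frac1{r\ell_1}+\epsilon$ and $\frac r{\ell_2}+\epsilon$. This gives
$$\Lambda\ge\log(1+1/\xi)+r\log(1+1/\eta)+\epsilon\big(r\ell_1\log(1+\xi)+\ell_2\log(1+\eta)\big).$$
With (11) and (15), we get $c\le G\le C$.

Now take $\tau=-G-t$ with $0<t\le1$. The last inequality shows that $X,Y\le C$ at the chosen point. We also have $x\le X$, $y\le Y$ and $xy^r=e^\tau\ge c$. So $x,y,X,Y$ all lie in $[c,C]$, and $|s|\le C$.

Replacing $s$ by $0$ changes each term of $X$ and $Y$ by a bounded factor. Letting $t\to0$ proves (13).

For (14), we bound $\delta$ by a majorant argument, in the spirit of mean-field bounds in statistical mechanics. Consider the Taylor series in $h$
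$$\hat X=\frac{X(\tau+h,s)}{X(\tau,s)},\qquad \hat Y=\frac{Y(\tau+h,s)}{Y(\tau,s)},\qquad Z=\hat X+\hat Y-2 .$$
They have nonnegative coefficients, and $Z(0)=0$. Write
$$\frac{X_s(\tau+h,s)}{X(\tau,s)}=\delta+E_1,\qquad \frac{Y_s(\tau+h,s)}{Y(\tau,s)}=-\delta+E_2.$$
Since $|\sigma|\le\lambda$, we have $\pm E_i\ll\lambda Z$. Equation (12) becomes
$$\delta Z'=\hat X\hat Y-E_1\hat Y'+E_2\hat X'\ll(1+Z)^2+\lambda ZZ'.$$
Integration gives
$$\delta Z\ll h(1+Z)^2+\tfrac\lambda2Z^2 .$$

By induction on the degree, every truncation of $Z$ is at most $\delta/\lambda$ at $h=\delta^2/(8\lambda)$. All terms are nonnegative, so $X$ and $Y$ converge at $\tau+\delta^2/(8\lambda)$. Hence $\delta^2\le8\lambda t$, that is,
$$\varphi_\tau+\psi_\tau\ge(8\lambda t)^{-1/2}.$$
By (9), $Y_\tau\le CX_\tau$. So $X_\tau\ge ct^{-1/2}$, and replacing $s$ by $0$ proves (14). ∎

**Proposition 4.** *We have $|G(r)-G(r')|\le C|r-r'|$ on $[1,\ell_2/2]$.*

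*Proof.* Let $z^m$ occur in $X_r$. Then $|\sigma_{r'}(m)|\le n:=\lceil|r-r'|m_1+\lambda\rceil$.

If $r'<r$, then $\sigma_{r'}(m+(n,0))\ge0$. Using $X_r\gg x$, Lemma 1 and (13), we get
$$[z^m]X_r\le[z^mx^n]X_r^{n+1}\le[z^mx^n]X_{r'}^{n+1}\le C^{n+1}e^{G(r')(m_1+n)}.$$
If $r'>r$, the same bound follows from the coefficient of $z^my^n$ in $XY^n$.

Hence $G(r)\le G(r')+C|r-r'|$ in both cases. Exchanging $r$ and $r'$ finishes the proof. ∎

## 5. Gluing quiver representations

Estimate (14) shows that some coefficients of $X$ are large. We now show that one large coefficient forces the later ones to be large.

Gluing on the universal cover of a quiver is due to Weist [We]. A product estimate, in a different model, also drives [Ok]. The new point is to compare Euler characteristics through tautological classes. This lets us glue arbitrary representations.

### 5.1. Framed moduli

Let $K$ be the quiver with $\ell_1$ sources, $\ell_2$ sinks, and one arrow from each source to each sink. Let $\Gamma$ be its universal cover. It is a tree in which each source has $\ell_2$ neighbours and each sink has $\ell_1$.

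Let $r$ be irrational. For a finite-dimensional representation $M$ of $K$ or $\Gamma$, put
$$\sigma(M)=r\cdot(\text{total dimension at sources})-(\text{total dimension at sinks}).$$
Let $V$ be a finite set of sinks. A *piece at $V$* is a representation $M$ with vectors $e_v\in M_v$, for $v\in V$, such that:

- **(P1)** every subrepresentation $P\subset M$ has $\sigma(P)\le0$;
- **(P2)** every subrepresentation $P$ containing all the $e_v$ has $\sigma(P)\le\sigma(M)$.

Condition (P2) says that every quotient of $M/\langle e_v\rangle$ has $\sigma\ge0$. Both this condition on quotients and condition (P1) are preserved by extensions.

Since $r$ is irrational, pieces are exactly the stable representations of the quiver with one extra vertex, of dimension one and weight $-\sigma(M)$, with an arrow to each $v\in V$. There are no strictly semistable ones. Let $\mathcal M_V(\mathbf d)$ be their moduli space, and put
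$$A_V=\sum_{\mathbf d}\chi(\mathcal M_V(\mathbf d))\,\mathbf t^{\mathbf d}.$$
We use three known facts.

**(a)** The space $\mathcal M_V(\mathbf d)$ is a smooth projective fine moduli space [Ki]. Its cohomology is generated by the Chern classes of the universal bundles [KW]. We normalize the bundle at the extra vertex to be trivial. In particular, $\chi$ is the total Betti number.

**(b)** We have $A_V=\prod_{v\in V}A_v$. Indeed, the fixed points of the torus scaling the $e_v$ are the direct sums of pieces at the individual vertices.

**(c)** Set all source variables equal to $x$ and all sink variables equal to $y$. Then $A_v$ becomes the same series $A(x,y)$ for $K$ and for $\Gamma$, and
$$X=xA^{\ell_2}.$$

The first assertion in (c) is the covering formula of [We] and [RW, Theorem 4.2]. It says that the Euler characteristic of a stable moduli space is the sum of those of its lifts to the universal cover, up to deck transformations.

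The second assertion follows from [Br, Theorems 1.4 and 1.5]. For an acyclic quiver, these say that wall-crossing from the positive chamber to the weight $\sigma$ multiplies the framing monomial of $V$ by $A_V$. For $K$, this wall-crossing specializes to $U^{-1}$ (see [RW, §6], where the dual orientation is used). The variable $x$ transforms as the framing monomial of the set of all sinks.

Fact (a) has the following consequence.

**Comparison principle.** Suppose a product of such moduli spaces carries a family of pieces at $V$ of dimension vector $\mathbf d$. Suppose that every universal bundle of every factor occurs among the bundles of the family, up to a trivial summand. Then the classifying map to $\mathcal M_V(\mathbf d)$ is surjective on cohomology. Hence $\chi(\mathcal M_V(\mathbf d))$ is at least the product of the Euler characteristics of the factors.

For a piece at a single sink, call $-\sigma(M)$ its *deficit*. It lies in $[0,1]$, by (P1) for $M$ and (P2) for $\mathbb Ce_v$. Therefore
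$$A=y+\sum_{n\ge0}\mathsf a_n\,x^ny^{\lceil rn\rceil},\qquad \mathsf a_n\ge0. \tag{16}$$
The term $y$ comes from the simple representation, which has deficit $1$. The term $\mathsf a_0=1$ comes from $M=0$. We say that the pieces counted by $\mathsf a_n$ have *size* $n$. Their deficit is $\omega_n=\lceil rn\rceil-rn$.

Any finite set of coefficients of $X_r$ is unchanged when $r$ decreases slightly. So (16) also holds for rational $r$, with $A=(X/x)^{1/\ell_2}$.

**Proposition 5.** *There are $\gamma\in(0,1)$ and $C$ such that, for all $r\in(1,\ell_2/2]$ and all integers $n\ge1$, $j\ge0$ and $n'\ge j(n+Cn^\gamma)$,*
$$\mathsf a_{n'}\ge\big(\mathsf a_n\,e^{-Cn^\gamma}\big)^j .$$

By the preceding remark, we may assume that $r$ is irrational. Put $\nu=\ell_2-1$. Then $\nu\ge2$ and $1<r<(\nu+1)/2$.

A *branch piece* is a piece at a sink of $\Gamma$ which vanishes at a prescribed neighbour $u$ of that sink. Stable representations have connected support, so a branch piece lives in one component of $\Gamma\setminus\{u\}$. Let
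$$B=y+\sum_{n\ge0}\mathsf b_nx^ny^{\lceil rn\rceil}$$
be the part of $A$ that counts branch pieces. By the symmetry of $\Gamma$, it does not depend on the choices. We have $\mathsf b_0=1$ and $\mathsf b_n\le\mathsf a_n$.

### 5.2. Joining branch pieces

**Lemma 6.** *For $n,n'\ge0$, we have $\mathsf b_{n+1}\ge\mathsf b_n$ and $\mathsf b_{n+n'+2}\ge\mathsf b_n\mathsf b_{n'}$.*

*Proof.* Let $u$ be a source with neighbours $v,v_1,\dots,v_\nu$. Take branch pieces $(M_i,e_i)$ at $v_i$ that vanish at $u$. Their supports are disjoint. Let $\Omega$ be the sum of their deficits.

Form $M$ from $\bigoplus M_i$ by adding a vector $p$ at $u$ and a vector $e$ at $v$. The arrows send $p$ to $e,e_1,\dots,e_\nu$.

A subrepresentation not containing $p$ has $\sigma\le0$, and it has $\sigma\le-1$ if it contains $e$. A subrepresentation containing $p$ has $\sigma\le r-1-\Omega=\sigma(M)$. So $(M,e)$ is a piece whenever
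$$r-1<\Omega<r.$$
It is a branch piece, because $v$ has a neighbour other than $u$. Distinct tuples of dimension vectors give distinct dimension vectors for $M$, and the comparison principle applies.

Take $M_1$ of size $n$, and take each other $M_i$ to be zero or simple. Since $0<r-\omega_n<\nu$, we can arrange $r-1<\Omega<r$. This proves $\mathsf b_{n+1}\ge\mathsf b_n$.

Now take $M_1,M_2$ of sizes $n,n'$, and put $\Sigma=\omega_n+\omega_{n'}$. There are four cases. Irrationality of $r$ excludes the boundary values.

*Case 1: $r-\nu+1<\Sigma<r$.* Choose the other $\nu-2$ pieces zero or simple so that $r-1<\Omega<r$. This gives $\mathsf b_{n+n'+1}\ge\mathsf b_n\mathsf b_{n'}$.

*Case 2: $\Sigma<r-\nu+1$.* Then $\nu=2$, $r<3/2$ and $\omega_{n+1}=\omega_n+2-r$. So $\omega_{n+1}+\omega_{n'}\in[2-r,1)$, and Case 1 applies to $(n+1,n')$.

*Case 3: $r<\Sigma<2r-1$.* Then $\omega_n>r-1$, so $\omega_{n+1}=\omega_n+1-r$. Thus $\omega_{n+1}+\omega_{n'}\in(1,r)$, and Case 1 applies to $(n+1,n')$.

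*Case 4: $\Sigma>2r-1$.* Add to $M_1\oplus M_2$ two vectors $p_1,p_2$ at $u$ and one vector $e$ at $v$. Send $p_i$ to $e$ at $v$, to $e_i$ at $v_i$, and to zero elsewhere. Then $\sigma(M)=2r-1-\Sigma<0$.

If a subrepresentation $P$ does not contain $e$, then $P_u\subset\mathbb C(p_1-p_2)$. So $\sigma(P)\le\max(0,r-\Sigma)=0$.

If $P$ contains $e$, then according as $\dim P_u$ is $0$, $1$ or $2$, the value $\sigma(P)$ is at most
$$-1,\qquad r-1-\min(\omega_n,\omega_{n'}),\qquad 2r-1-\Sigma.$$
Each of these is at most $\sigma(M)$, because $r>1$. So $M$ is a branch piece of size $n+n'+2$, and the comparison principle applies.

Together with monotonicity, each case gives the second inequality. ∎

### 5.3. Reduction to branch pieces

A general piece may occupy all the neighbours of its framing vertex. We move the framing to the edge of its support at sublinear cost.

**Lemma 7.** *There are $\gamma\in(0,1)$ and $C$ such that $\mathsf a_n\le e^{Cn^\gamma}\,\mathsf b_{n+\lfloor Cn^\gamma\rfloor}$ for all $n\ge1$.*

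*Proof.* Root $\Gamma$ at a sink $o$. For each sink $v$, fix a child $u(v)$.

**Step 1: one move.** Given a sink $v$, let $v_1,\dots,v_\nu$ be the children of $u(v)$. The sources $u(v_i)$ have $\nu^2$ children in all. Omit any one of these, and call the set of the others $V$.

Let $W$ be the representation that is one-dimensional at $v$, $u(v)$, the $v_i$, the $u(v_i)$ and the vertices of $V$, with identity maps. Let $w_v$ be its basis vector at $v$. For a piece $(M,e)$ at $v$, put
$$M'=(M\oplus W)/\mathbb C(e-w_v).$$
Frame $M'$ by the basis vectors of $W$ at $V$. We claim that $M'$ is a piece at $V$.

For (P1), note that $M'$ is an extension of $W/\mathbb Cw_v$ by $M$. A subrepresentation of $W/\mathbb Cw_v$ with one source has at least $\nu\ge r$ sinks. One with $j\ge2$ sources has at least $j\nu-1\ge jr$ sinks, because $\nu-r>1/2$. This proves (P1).

For (P2), note that $M'$ modulo its framing vectors is an extension of $M/\mathbb Ce$ by a quotient of $\overline W$. Here $\overline W$ is $W$ modulo its vectors at $V$. If a quotient of $\overline W$ is nonzero at a sink $v'$, it is also nonzero at $u(v')$. Since $r>1$, every such quotient has $\sigma\ge0$. This proves (P2).

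In families, this construction adds only trivial bundles. The comparison principle and (b) give
$$\mathbf t^{\dim(W/\mathbb Cw_v)}A_v\ll\prod_{v'\in V}A_{v'} . \tag{17}$$

**Step 2: iteration.** Start with the set of *ends* $\{o\}$. A move replaces an end $v$ by a set $V$ as above. After $h$ moves, the set $\mathcal E$ of ends has $1+h(\nu^2-2)$ elements, and (17) gives
$$\mathbf t^{\mathbf w}A_o\ll\prod_{v\in\mathcal E}A_v. \tag{18}$$
The dimension vector $\mathbf w$ has total source dimension $h(\nu+1)$. It vanishes at $u(v)$ for each $v\in\mathcal E$.

**Step 3: choice of moves.** Let $\mathbf d$ be the dimension vector of a piece of size $n$ at $o$. Define the *mass* of a vertex as the sum of $\mathbf d$ over its strict descendants.

Proceed in rounds. In each round, make a move at every end of positive mass, and omit the candidate of largest mass. The total mass of the ends is multiplied by at most $1-\nu^{-2}$ in each round. So round $i\ge0$ has at most
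$$\min\{\nu^{2i},\ Cn(1-\nu^{-2})^i\}$$
moves. Split the sum over $i$ where $\nu^{2i}$ reaches $\sqrt n$. This shows that the process stops after $h\le Cn^{\gamma_0}$ moves, for some $\gamma_0<1$ depending only on $\nu$. At that point, $\mathbf d$ vanishes at $u(v)$ for every end $v$.

**Step 4: counting.** Fix a sequence of moves arising in Step 3. In (18), set the variables at $u(v)$ equal to zero for all $v\in\mathcal E$. Set the other source variables equal to $x$ and all sink variables equal to $1$.

The vectors $\mathbf d$ that lead to this sequence then contribute to $\mathsf a_n$ at most
$$[x^{n_1}]B(x,1)^{|\mathcal E|}\le(n_1+2)^{|\mathcal E|}\,\mathsf b_{n_1+2|\mathcal E|},\qquad n_1=n+h(\nu+1).$$
The inequality uses Lemma 6. There are at most $\exp(Cn^{\gamma_0}\log 2n)$ sequences of moves. Summing over them and using monotonicity of $\mathsf b_n$ proves the lemma for any $\gamma\in(\gamma_0,1)$. ∎

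*Proof of Proposition 5.* Put $n_*=n+\lfloor Cn^\gamma\rfloor$. If $n'\ge j(n_*+2)$, then Lemmas 6 and 7 give
$$\mathsf a_{n'}\ge\mathsf b_{n'}\ge\mathsf b_{n_*}^{\,j}\ge(\mathsf a_ne^{-Cn^\gamma})^j.$$
Now enlarge $C$. ∎

## 6. Proof of Theorem B

First let $d=k(a,b)$ with $(a,b)$ primitive and $r=b/a\in[1,\ell_2/2]$. Write $f=f_{a,b}$, $D=ka$ and $\rho=e^{-aG(r)}<1$. We prove
$$GD-CD^{1-\kappa}\le\log N(d)\le GD+C. \tag{19}$$

**Step 1: the upper bound.** By (6), the part of $X/x$ with $\sigma=0$ is $f^b$. So (13) gives
$$f(\rho)^b\le C. \tag{20}$$
Hence $N(d)\rho^k\le C$, which is the upper bound.

**Step 2: the lower bound for $r=1$.** By (16) and (4), $A=y+E(xy)^{\ell_1}$. Put $p=(\ell_1-1)(\ell_2-1)\ge2$. Lagrange inversion gives
$$[w^k]E^j=\frac{j}{pk+j}\binom{pk+j}{k}.$$
Apply Stirling's formula with $j=\ell_1$ and with $j=\ell_1\ell_2$. This yields
$$G(1)=\log\frac{p^p}{(p-1)^{p-1}},\qquad \log N(k,k)=kG(1)+O(\log 2k).$$
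From now on, assume $r>1$.

**Step 3: all $\mathsf a_n$ are large.** Put $\mu_n=\mathsf a_ne^{-Gn}$. Since $X=xA^{\ell_2}$, Proposition 3 gives
$$\sum_n\mu_n\le C,\qquad 1+\sum_nn\mu_ne^{-tn}\ge c\,t^{-1/2}\quad(0<t\le1).$$

Take $t=J^{-3}$ with $J$ large. The right side of the second inequality is $cJ^{3/2}$. The terms with $n<J$ contribute at most $CJ$. The terms with $n>J^4$ contribute at most $CJ^4e^{-J}$. So some $n\in[J,J^4]$ has $n\mu_n\ge J^{-4}$, and hence $\mu_n\ge n^{-5}$.

Given a large $n'$, choose $J=(n')^{1/8}$. Proposition 5 gives
$$\log\mathsf a_{n'}\ge\Big\lfloor\frac{n'}{n+Cn^\gamma}\Big\rfloor(Gn-Cn^\gamma)\ge Gn'-C(n'n^{\gamma-1}+n).$$
With $\kappa_0=(1-\gamma)/8$, we obtain, uniformly in $r$,
$$\log\mathsf a_{n'}\ge Gn'-C(n')^{1-\kappa_0}. \tag{21}$$

**Step 4: passage to the coefficients of $f$.** By (2), $N(d)\ge1$, so we may assume that $D$ is large. Put
$$k'=\lceil\sqrt D/a\rceil,\qquad n'=k'a\in[\sqrt D,D],\qquad \varepsilon=(n')^{-\kappa_0/2}.$$

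The part of $A$ with $\sigma=0$ is $f^{b/\ell_2}$. Hence $[w^{k'}]f^b\ge\mathsf a_{n'}$. Evaluate $\prod_{j\le k'}(1+w^j)^{bc_j}$ at $w=\rho e^{\varepsilon a}$ and take logarithms. By (21),
$$b\sum_{j\le k'}c_j\rho^je^{\varepsilon aj}\ge\varepsilon n'-C(n')^{1-\kappa_0}.$$
The right side tends to infinity with $D$.

On the other hand, (20) gives $b\sum_jc_j\rho^j\le2b\log f(\rho)\le C$. So the terms with $aj\le1/\varepsilon$ contribute a bounded amount. Therefore some $j\le k'$ satisfies
$$aj>1/\varepsilon,\qquad bc_j\rho^je^{\varepsilon aj}\ge1/k'.$$
For this $j$,
$$\log(c_j/k)\ge(G-\varepsilon)aj-C\log D\ge(G-C\varepsilon\log D)\,aj>0.$$

Write $k=hj+i$ with $0\le i<j$. Then $ia\le(k'-1)a<\sqrt D$. By (2), with the convention $c_0=1$,
$$N(d)\ge c_i\binom{c_j}{h}\ge(c_j/k)^h.$$
Hence
$$\log N(d)\ge(G-C\varepsilon\log D)(D-\sqrt D).$$
Since $\varepsilon\le D^{-\kappa_0/4}$, this proves (19) with $\kappa=\kappa_0/5$.

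**Step 5: definition of $g$, and parts 1 and 2.** Define $g(a,b)=aG(b/a)$ for $1\le b/a\le\ell_2/2$. For $2/\ell_1\le b/a\le1$, define it in the same way after exchanging $(a,\ell_1)$ and $(b,\ell_2)$. The two definitions agree on the diagonal by Step 2.

On the chamber $2/\ell_1\le b/a\le\ell_2/2$, the function $g$ is positive by Proposition 3 and Lipschitz by Proposition 4. Inequalities (11) and (15) give the bounds in part 2. On this chamber, $\|d\|$ is comparable to each coordinate of $d$, so (19) gives part 1 there.

The maps $\mathsf T_1,\mathsf T_2$ are the reflections in the two boundary rays of the chamber, for the Lorentzian form $\|\cdot\|^2$. They generate an infinite dihedral group, and the translates of the chamber tile $\mathcal C$ in a locally finite way. Extend $g$ invariantly. The extension is locally Lipschitz. Both $\|d\|$ and $N(d)$ are invariant, the latter by [GP, Theorem 7]. So part 1 holds on all of $\mathcal C$.

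**Step 6: part 3.** By part 1, the radius of convergence of $f_{a,b}$ is $e^{-g(a,b)}$. By Pringsheim's theorem, this point is a singularity of $f_{a,b}$. By Theorem A, $f_{a,b}$ has a minimal polynomial with coefficients in $\mathbb Q[w]$. Every singularity is a zero of its discriminant or of its leading coefficient. So $e^{-g(a,b)}$ is algebraic.

Finally, (20) and invariance show that the series $f_{a,b}$ converges at this singularity. The singularity is therefore not a pole, and $f_{a,b}$ is not rational. ∎

Corollary C follows from Theorem B, since $N(a,b)=m\,\chi_m(a,b)$ and $\|(a,b)\|\le Ca$ on $\mathcal C$.
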